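\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\setlist{itemsep=0ex,topsep=0ex,parsep=0.4ex}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}

\title{Ramsey equivalence of connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ramsey class of a graph $H$ consists of the graphs that contain a monochromatic copy of $H$ whenever their edges are coloured red and blue. We prove that non-isomorphic connected graphs have distinct Ramsey classes. This answers a question of Fox, Grinshpun, Liebenau, Person, and Szab\'o.
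\end{abstract}

\section{Introduction}

The \emph{Ramsey class} $\R(H)$ of a graph $H$ is the set of graphs $G$ such that every colouring of the edges of $G$ in red and blue has a monochromatic, not necessarily induced, copy of $H$. Graphs with the same Ramsey class are called \emph{Ramsey equivalent}. We show that for connected graphs Ramsey equivalence is the same as isomorphism.

\begin{theorem}\label{main}
If $H_1$ and $H_2$ are non-isomorphic connected graphs, then $\R(H_1)\neq\R(H_2)$.
\end{theorem}

The study of Ramsey equivalence was initiated by Szab\'o, Zumstein, and Z\"urcher \cite{SZZ}. Connectivity is needed in Theorem \ref{main}: Bloom and Liebenau \cite{BL} showed that for $n\geq4$ the clique $K_n$ is Ramsey equivalent to the disjoint union of $K_n$ and $K_{n-1}$. Fox, Grinshpun, Liebenau, Person, and Szab\'o \cite{F} proved that a clique is not equivalent to any other connected graph, and asked whether two non-isomorphic connected graphs can ever be equivalent. Axenovich, Rollin, and Ueckerdt \cite{ARU} excluded this when one of the graphs is a path, a star, or has at most five vertices. Clemens, Liebenau, and Reding \cite{CLR} excluded it when both graphs are $3$-connected, and Savery \cite{S} when their chromatic numbers differ. See also Liu \cite{L} for highly connected hypergraphs. Recently, Axenovich and Schmitteckert \cite{AS} settled the analogous question for vertex colourings. Theorem \ref{main} answers the original question.

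In the main case of the proof we construct a graph in $\R(H_1)$ with a colouring in which every monochromatic $H_1$ is a whole red component. As with the signal senders of Burr, Erd\H{o}s, and Lov\'asz \cite{BEL}, we attach auxiliary graphs that force colours on prescribed edges. They are built by repeated amalgamation in the spirit of Ne\v{s}et\v{r}il and R\"odl \cite{NR}, using the girth Ramsey theorem of Reiher and R\"odl \cite{RR}. Forcing the edges at a vertex by working only inside its neighbourhood is an idea of \cite{F}. The difficulty is that a graph with small vertex cuts may be assembled from fragments of many auxiliary graphs. We rule this out by a density count and a periodicity argument.

Section \ref{sec:notation} collects the tools and states the forcing result, Proposition \ref{force}. We derive Theorem \ref{main} in Section \ref{sec:main} and prove the proposition in Section \ref{sec:force}. Section \ref{sec:conclusions} contains some remarks.

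\section{Notation and Ramsey properties}\label{sec:notation}

We write $|Y|$ and $\|Y\|$ for the numbers of vertices and edges of a graph $Y$, and $Y-T$ for the graph obtained by deleting the edges of $T$. A \emph{colouring} is a red/blue colouring of edges. It is \emph{$H$-free} if it has no monochromatic copy of $H$. If a connected graph is rooted at a vertex, the \emph{root} of a block is its vertex closest to that vertex.

Erd\H{o}s and Hajnal \cite{EH} showed that for each $r\geq2$ there are $r$-uniform hypergraphs of arbitrarily large girth and chromatic number. We also use the following theorem, in the form stated in \cite[Theorem 1.2]{RRS}. A set of graphs is a \emph{forest of copies} if it can be ordered so that each member meets the union of the earlier ones in nothing, in a vertex, or in an edge with its two ends.

\begin{theorem}[Reiher and R\"odl \cite{RR}]\label{girth}
For every graph $L$ and every $n$ there is a graph with a system of induced copies of $L$ such that every colouring makes one of these copies monochromatic, and any $j$ of them, $2\leq j\leq n$, can be extended to a forest of copies by adding at most $j-2$ further members of the system.
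\end{theorem}

The next observation will be used three times.

\begin{lemma}\label{period}
Let $E$ be a finite nonempty set, let $f\colon E\to E$, and let $\lambda(h)$ and $n_r(h)$ be nonnegative integers for $h\in E$ and $r\geq0$. It is impossible that $n_r(h)\leq n_r(f(h))$ for all $h$ and all $r\leq\lambda(f(h))$, with strict inequality whenever $r=\lambda(f(h))$.
\end{lemma}

\begin{proof}
Take a periodic orbit of $f$, let $r$ be the minimum of $\lambda$ on it, and follow $n_r$ around the orbit.
\end{proof}

\subsection{Sparse graphs}

Fix connected graphs $H_1$ and $H_2$, not both trees, and let $\ell=\max\{|H_1|,|H_2|\}$. Let $m>1$ be the larger of their $2$-densities, that is, the maximum of $(\|Y\|-1)/(|Y|-2)$ over their subgraphs $Y$ with $|Y|\geq3$. Fix an inclusion-minimal subgraph $P$ attaining $m$, and put
$$\rho(Y)=m|Y|-\|Y\|.$$
Call a graph \emph{sparse} if $\rho\geq 2m-1$ for all its subgraphs with at least two vertices, and \emph{light} if it is sparse and contains no copy of $P$. Both $H_1$ and $H_2$ are sparse, and forests are light. We have $\rho(K_2)=\rho(P)=2m-1$, while $\rho>2m-1$ for every proper subgraph of $P$ with at least three vertices. The graph $P$ is $2$-connected, since otherwise $\rho(P)\geq3m-2$.

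\begin{lemma}\label{glue}
If sparse graphs $Y_1$ and $Y_2$ meet in nothing, a vertex, or an edge, then $Y=Y_1\cup Y_2$ is sparse and each copy of $P$ in $Y$ lies in $Y_1$ or in $Y_2$.
\end{lemma}

\begin{proof}
For $A\subseteq V(Y)$ and $A_i=A\cap V(Y_i)$ we have
$$\rho(Y[A])=\rho(Y[A_1])+\rho(Y[A_2])-\rho(Y[A_1\cap A_2])\geq\max_i\rho(Y[A_i]).$$
So $Y$ is sparse, and hence its copies of $P$ are induced. If $A$ spans a copy lying in neither $Y_i$, then $3\leq|A_1|<|A|$ by $2$-connectivity, and so $\rho(P)>2m-1$.
\end{proof}

\begin{lemma}\label{forest}
Every sparse graph $H$ contains a forest $T_0$, each component of which is an induced subgraph of $H$, such that $H-T_0$ is light.
\end{lemma}

\begin{proof}
Split a family of copies of $P$ in a sparse graph into \emph{groups}, the components of the relation of sharing an edge. Order a group, starting from any member, so that each member shares an edge with an earlier one. By induction, the union $C$ of the members preceding $Q$ has $\rho(C)=2m-1$, and $C\cap Q$ is a single edge. Indeed, $\rho(C\cap Q)=2(2m-1)-\rho(C\cup Q)\leq2m-1$, and $Q\not\subseteq C$ by Lemma \ref{glue}. In particular, $j$ copies of $P$ cover at least $j(\|P\|-1)+1$ edges, and hence at least $j(|P|-2)+2$ vertices.

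By Hall's theorem, we can choose pairwise disjoint sets of $|P|-2$ vertices, one in each copy of $P$ in $H$. If $P$ has no vertex cover of size two, each set contains an edge of its copy, and we let $T_0$ be the resulting matching. Otherwise, $2$-connectivity and minimality give $P=K_3$ or $P=K_{2,t}$ with $t\geq2$. If $P=K_3$, then $m=2$ and $H$ is $3$-degenerate. So its vertices can be partitioned into two sets inducing forests, and we let $T_0$ be the union of these forests.

Let $P=K_{2,t}$, so that $m=2-1/t$ and sparse graphs are triangle-free. Let $\cP$ be a family of copies of $P$ in a sparse graph $Y$, and call an edge \emph{free} if it lies in no member. We prove by induction on $|\cP|$ that one can choose distinct vertices $x_Q\in V(Q)$, $Q\in\cP$, so that each $x_Q$ has an unchosen neighbour in $Q$ and no free edge joins two chosen vertices. Joining each $x_Q$ to such a neighbour gives a star forest, whose components are induced, and this proves the lemma.

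We may assume that $\cP$ is nonempty and covers $V(Y)$. Call a vertex or an edge \emph{shared} if it lies in at least two members. For $Q\in\cP$, let $\alpha_Q$ count its shared edges, $\beta_Q$ its shared vertices lying on none of these edges, and $\gamma_Q$ its unshared vertices incident to free edges. By the first paragraph, there are at most $\sum_Q(1-\alpha_Q/2)$ groups, and a vertex counted by $\beta_Q$ lies in no other member of the group of $Q$. A vertex lying in $j\geq2$ groups is counted $j-1\geq j/2$ times too often when we add up the values of $\rho$ of the groups. Therefore
$$0<\rho(Y)\leq\sum_{Q\in\cP}\Big((2m-1)\big(1-\tfrac12\alpha_Q\big)-\tfrac12m\beta_Q-\tfrac12\gamma_Q\Big).$$
Choose $Q$ with $(2m-1)\alpha_Q+m\beta_Q+\gamma_Q<4m-2$. Then $\alpha_Q\leq1$ and $\alpha_Q+\beta_Q\leq2$, so $Q$ has no three independent shared vertices. Moreover, $2\alpha_Q+\beta_Q+\gamma_Q<6-4/t\leq|Q|$. So $Q$ has an unshared vertex $x_Q$ on no free edge.

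If $x_Q$ has an unshared neighbour in $Q$, apply induction to $\cP\setminus\{Q\}$. Otherwise $x_Q$ has exactly two neighbours $u$ and $v$. Delete the unshared vertices and edges of $Q$ and add the free edge $uv$. The new graph is sparse. To see this, consider a set of its vertices containing $u$ and $v$. If the set contains a third vertex of $Q$, it has lost an edge. If not, adding the other $t$ vertices of $Q$ to it in $Y$ lowers $\rho$ by at least $1$. Now apply induction to $\cP\setminus\{Q\}$. One of $u,v$ remains unchosen, as required.
\end{proof}

A \emph{forest cut} of a graph is a partition of its vertices into two \emph{sides} such that the edges between them form a forest. We use the same name for this forest. The \emph{rank} of a graph is the least number of forest cuts that have to be deleted, one after another, to make it light. The rank is finite, since one can delete stars, and it is monotone under taking subgraphs. It equals the largest rank of a block, because forest cuts of the blocks combine to a forest cut of the graph.

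Going through the blocks of a rooted connected graph away from the root, one can greedily choose a set $I$ with exactly one vertex in each block. This is the independent set used in \cite{AS}. Since every cycle lies in a block, $I$ and its complement form a forest cut. We fix such a cut and call it the \emph{clean cut}.

Let $D$ be a block containing $P$, and let $D^*$ be the union of the copies of $P$ in $D$. Fix a block of $D^*$ with the most edges, and call the blocks of $D^*$ isomorphic to it the \emph{cores} of $D$. An edge is \emph{good} if it lies in a core and neither of its ends lies in another core. For each vertex $c$ there is a good edge avoiding $c$. Indeed, root a component of $D^*$ containing a core, at $c$ if possible, take a core farthest from the root, and take an edge avoiding the root of that core.

\subsection{Forcing a colouring}

Let $H\in\{H_1,H_2\}$ contain $P$. Consider a set of pairwise disjoint graphs, called \emph{models}, each of them red or blue. A \emph{picture} is a graph with a \emph{prescribed} colouring and a partition of its vertices into \emph{cells}, where each cell induces a copy of a model, in the colour of that model and with a fixed isomorphism. The \emph{role} of a vertex is the corresponding vertex of the model. Edges between distinct cells are \emph{links}. Copies of pictures always preserve cells, roles and prescribed colours.

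A \emph{frame} is a picture whose links are partitioned into monochromatic subgraphs, called \emph{tiles}, of the following three kinds.
\begin{itemize}
\item A \emph{plain tile} is a copy of a subgraph of $H$ whose vertices lie in distinct cells and have the same role. Its edges are \emph{plain links}.
\item A \emph{cut tile} is a copy of a subgraph of $H$ whose vertices lie in distinct cells. Its edges are \emph{cut links}.
\item A \emph{broken tile} is a copy of $D-e$, where $e=ab$ is a good edge of a block $D$ of $H$. The vertices $a$ and $b$ lie in one cell, the \emph{seat}, whose colour is opposite to that of the tile. The other vertices lie in distinct further cells and have the same role. The edges at $a$ and $b$ are cut links and the remaining edges are plain links.
\end{itemize}
Each cut link comes with a nonempty forest cut of $H$ and a bijection between its two ends and the two sides of the cut. We require that the incidence graph of tiles and cells has girth greater than $2\ell$, and that broken tiles whose seats have the same model come from the same $D$ and $e$. A role is \emph{active} if it is the role of an end of a plain link, or of an end of a cut link whose side spans an edge of $H$.

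\begin{proposition}\label{force}
For every frame $X$ there is a picture $G$ with the following properties.
\begin{enumerate}[(i)]
\item Every $H$-free colouring of $G$, possibly after swapping the colours, agrees with the prescribed colouring on all links of some copy of $X$.
\item Every link at a vertex of inactive role is a copy of a link of $X$.
\item Every $2$-connected subgraph $S$ with $|S|\leq\ell$ that is monochromatic in the prescribed colouring satisfies one of the following.
\begin{enumerate}[(a)]
\item $S$ lies in a cell.
\item $S$ is light.
\item $S$ lies in a copy of a plain tile of its colour.
\item $S$ embeds in $H-T$, where $T$ is the cut of a link of the opposite colour, or $S$ is red and $T$ is the clean cut.
\item The rank of $S$ is at most the rank of some cut tile of its colour.
\item For some broken tile $D-e$ of its colour, $S$ contains no copy of $D$, and each role occurring in $S$ occurs in a broken tile whose seat has the same model as the seat of this tile.
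\end{enumerate}
\end{enumerate}
\end{proposition}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We may assume that both graphs have an edge.

\subsection{Graphs with cycles}

Assume that $H_1$ and $H_2$ are not both trees. If one of them, say $H_1$, is light, apply Theorem \ref{girth} with $L=H_1$ and $n=\|P\|$. The union of the system lies in $\R(H_1)$. By Lemma \ref{glue} it contains no $P$, and hence no $H_2$. So we assume that both graphs contain $P$.

Let $k\geq1$ be the larger of their ranks. Call a block of $H_1$ or $H_2$ \emph{heavy} if it has rank $k$. A \emph{cluster} of $H_i$ is a component of the union of its heavy blocks. Considering both graphs, let $B$ be a heavy block with the most edges and $K$ a cluster with the most edges. By monotonicity of the rank, every copy of $B$ in $H_i$ is a block and every copy of $K$ is a cluster. In each case below we put $H=H_1$, root it at a vertex, and find a graph in $\R(H_1)\setminus\R(H_2)$.

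\textbf{Case 1: one of the graphs, say $H_1$, does not contain $B$.} Let $X$ be a blue copy of $H$, viewed as one plain tile on one-vertex cells. The graph $G$ of Proposition \ref{force} lies in $\R(H_1)$ by (i). By (iii), its prescribed colouring has no monochromatic $B$, and hence no monochromatic $H_2$.

From now on both graphs contain $B$. We need to force the colours of edges inside cells.

\textbf{Construction 1.} Let $X$ be a frame, let $F$ be a nonempty set of edges of one colour inside its cells, and let $M=\{e_1,\dots,e_n\}$ be a nonempty matching in $H$. Take a $2n|F|^n$-uniform hypergraph of girth greater than $\ell$ and chromatic number greater than $|F|^n$. For each of its vertices $v$ take copies $X_{v,1},\dots,X_{v,n}$ of $X$, all disjoint, using a separate set of models for each value of the second index. In each hyperedge choose disjoint $n$-tuples $(v_1,\dots,v_n)$, one for each $(f_1,\dots,f_n)\in F^n$. For each tuple add a copy of $H-M$ in the colour opposite to that of $F$. Identify the ends of $e_i$ with the ends of $f_i$ in $X_{v_i,i}$, and let all other vertices be new.

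If an $H$-free colouring gives all added copies of $H-M$ their prescribed colour, then it gives $F$ its prescribed colour in some copy of $X$. Otherwise, label each $v$ with a tuple of wrongly coloured edges of $F$, one from each $X_{v,i}$. A hyperedge with constant label gives a monochromatic $H$.

We shall divide the added graphs into cells and tiles along the blocks of $H$, so that the incidences within each of them form a tree. The broken tiles seated in $X_{v,i}$ will come from $e_i$. The result is then a frame.

\textbf{Construction 2.} Let $X$ be a frame and $F$ the set of all blue edges inside its cells. If $F$ is empty, let $X^+=X$. Otherwise, in each block of $H$ isomorphic to $B$ choose a good edge avoiding its root. These edges form a matching $M$. Apply Construction 1, and put each new vertex in a new cell of its own, with the following role. The root of $H$ gets the role of a new one-vertex model. Going through the blocks away from the root, each new vertex of a block gets the role of the root of that block. The blocks meeting $M$ in an edge become red broken tiles and the others become red plain tiles. Each new cut link gets a forest cut $T$ such that $H-T$ has rank $k-1$. Call the resulting frame $X^+$.

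Let $G(X)$ be the picture that Proposition \ref{force} gives for $X^+$. By (i) and Construction 1,
\begin{equation}\label{star}
\parbox{0.85\textwidth}{every $H$-free colouring of $G(X)$, possibly after swapping the colours, is as prescribed on all links and all blue edges of some copy of $X$.}
\end{equation}
Suppose that all links of $X$ are blue and that all its cut links have the clean cut. Then
\begin{equation}\label{red}
\text{every red copy of $B$ in the prescribed colouring of $G(X)$ lies in a cell.}
\end{equation}
Indeed, $B$ is not light, it lies in no red plain tile, the clean cut meets every copy of $B$ in $H$, there are no red cut tiles, and all red broken tiles have $D\cong B$. This excludes (b)--(f).

\textbf{Case 2: one of the graphs, say $H_1$, does not contain $K$.} Let $X$ be a single blue cell isomorphic to $H$. Then $G(X)\in\R(H_1)$ by \eqref{star}. The prescribed colouring has no red $B$ by \eqref{red}. By (iii), each block of a blue copy of $K$ would lie in a cell, and so the whole copy would lie in one cell. This is impossible, so $G(X)\notin\R(H_2)$.

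\textbf{Case 3: both graphs contain $K$.} Since they are not isomorphic, we may assume that $H_2$ is not a subgraph of $H_1$. Let $K^1,\dots,K^n$ be the copies of $K$ in $H$. Let $D_i$ be a block of $K^i$ farthest from the root of $H$, let $c_i$ be its root, and write $K^i=D_i\cup R_i$ with $D_i\cap R_i=\{c_i\}$. Choose a good edge $e_i$ of $D_i$ avoiding $c_i$. The matching $M=\{e_1,\dots,e_n\}$ is induced. Indeed, an edge between ends of two of these edges lies in a block that is not heavy, and both its ends would be the root of that block.

Apply Construction 1 with this $M$ to a single red cell isomorphic to $H$, where $F$ is the set of all its edges. Call cells with the resulting red models \emph{targets}. In each added blue copy of $H-M$, make each $R_i$ and each cluster not isomorphic to $K$ a blue cell, with one model for each of these subgraphs of $H$. Put each other new vertex of $D_i$ in a new cell with model $R_i$, in the role $c_i$. The remaining new vertices form one-vertex cells of a further model. The graphs $D_i-e_i$ become broken tiles, and the blocks that are not heavy become cut tiles. Give every cut link the clean cut. As $M$ is induced, a link has at most one end in a target, and we match such an end with the side $I$. Let $X$ be this frame and $G=G(X)$.

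In an $H$-free colouring of $G$, \eqref{star} and Construction 1 would give a monochromatic target. So $G\in\R(H_1)$. It remains to show that the prescribed colouring is $H_2$-free.

The roles in targets are inactive in $X^+$, so by (ii) every target is a red component. By \eqref{red}, a red copy of $H_2$ would meet a target and hence lie in it. But $H_2$ is not a subgraph of $H_1$.

Suppose that $\varphi$ embeds $K$ in the blue graph. Each block of $\varphi(K)$ has rank $k$, so it satisfies (a) or (f). No blue cell contains $K$, so some block satisfies (f), with a target model $\tau$ for the seat. Let $K=D\cup R$, $D\cap R=\{c\}$, be the decomposition belonging to $\tau$. The roles in this block are $c$ and vertices of $\tau$, and distinct target models have distinct models $R$. Since $\varphi(K)$ is connected, it follows that each of its blocks either satisfies (f) with $\tau$ or lies in a cell with model $R$. Hence every copy of $D$ in $\varphi(K)$ lies in such a cell, and edges of $\varphi(K)$ leave such a cell only at $c$.

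Let $E$ be the set of copies of $D$ in $K$. For $h\in E$, let $f(h)\in E$ be the subgraph of $R$ corresponding to $\varphi(h)$. Let $\lambda(h)$ be the distance in $K$ from $h$ to $c$, and let $n_r(h)$ count the members of $E$ within distance $r$ of $h$. If $r\leq\lambda(f(h))$, then paths of length at most $r$ in $\varphi(K)$ starting in $\varphi(h)$ stay in its cell. So $f$ maps the copies counted by $n_r(h)$ injectively to those counted by $n_r(f(h))$. If $r=\lambda(f(h))$, it misses $D$, which is not contained in $R$. This contradicts Lemma \ref{period}. Thus there is no blue $H_2$ either.

\subsection{Trees}

For a tree, let $s$ be the size of the smaller class of its bipartition and $r$ its radius. Let $H=H_1$ be the one of the two trees for which $(s,r,|H|)$ is lexicographically smaller or equal, and let $s$ and $r$ refer to $H$. Then $H_2$ is not a subgraph of $H$. If $s<s(H_2)$, then for large $n$ the graph $K_{2s-1,n}$ lies in $\R(H)$ and splits into $K_{s,n}$ and $K_{s-1,n}$, so it is not in $\R(H_2)$; this is a known argument, compare \cite{S}. If both trees are stars, use $K_{1,2\|H\|-1}$. So assume that $s(H_2)=s\geq2$ and $r(H_2)\geq r\geq2$. Let $U$ be a class of $H$ of size $s$.

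We define a graph $\Gamma$ whose vertices are partitioned into \emph{nodes} arranged in a rooted tree. Start with a descending chain of nodes
$$\{z'\},\ \{z\},\ A,\ J_0,\ J_1,\ \dots,\ J_{r-1},\ W,$$
where $|A|=|J_i|=s-1$ and $W$ induces a red copy of $H$ with classes $W_1$ and $W_2$. Give each $J_i$ a further child $\{w_i\}$. For each $b\in W_2$, give $W$ a child $A_b$ of size $s-1$, and give $A_b$ a child $\{w_b\}$. The remaining edges are as follows.
\begin{itemize}
\item Red: the edge $z'z$, a perfect matching between $J_{i-1}$ and $J_i$ for each $i\geq1$, all edges from $w_i$ to $A$, and all edges from $w_b$ to $A_b$.
\item Blue: all edges from $z$ to $A$, from $w_i$ to $J_i$, from $b$ to $A_b$, from $w_b$ to $J_{r-1}$, and from $W_1$ to $J_{r-1}$.
\end{itemize}
Let $\Gamma^\infty$ be obtained by replacing, from the leaves upwards, the subtree of each non-root node by infinitely many copies, all attached to the higher nodes in the same way. Each monochromatic component of $\Gamma^\infty$ is a copy of $H$, a tree of radius $r-1$, or a bipartite graph with a class of size at most $s-1$. So this colouring is $H_2$-free. By compactness, it suffices to show that $\Gamma^\infty$ has no $H$-free colouring.

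Suppose that it has one. By the pigeonhole principle, applied from the leaves upwards, we may assume that all copies of each edge of $\Gamma$ have the same colour. There is no monochromatic $K_{s,\infty}$, so each $w_i$ and each $w_b$ has exactly $s-1$ edges of each colour.

We claim that the edges from $w_i$ to $A$ all have the same colour. Otherwise $w_i$ has $j\geq1$ red edges to $A$ and $p=s-1-j\geq1$ red edges to $J_i$. Assume first that some $x\in U$ separates two other vertices of $U$. Split the components of $H-x$ into two families, containing $s_1\geq1$ and $s_2\geq1$ vertices of $U$. Map $x$ to a red neighbour of $w_i$ in one copy of $A$, and use a separate copy of $J_i$ below it for each family. There is room for all of $U$, because
$$\max\{s_1-p,0\}+\max\{s_2-p,0\}\leq s-2-p=j-1.$$
Mapping the other vertices to copies of $w_i$ gives a red $H$. If there is no such $x$, then the vertices of $U$ have a common neighbour and $r=2$. For $a\in A$ the edges $za$ and $aw_i$ have different colours, since otherwise their copies form an infinitely branching monochromatic tree of height two. So $z$ has edges of both colours to $A$, and we get such a tree rooted at $z'$. This proves the claim.

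Suppose that a node $N$ of size $s-1$ is completely joined in one colour to a vertex below it. Then no edge from $N$ to a higher node has this colour. Otherwise, map a vertex $y\notin U$ of degree at least two to the upper end of that edge. Each component of $H-y$ has at most $s-1$ vertices in $U$, so it can be embedded using its own copy of $N$.

Applying this to $A$ and $z$, we see that the colour between $w_i$ and $A$ does not depend on $i$. Say that it is red. Then the edges from $w_i$ to $J_i$ are blue, and so the matchings are red. Every edge from $J_{r-1}$ to a lower node is blue, since otherwise there is an infinitely branching red tree of height $r$. Hence the edges from $w_b$ to $A_b$ are red, and those from $b$ to $A_b$ are blue.

The node $W$ contains a blue edge $ab$ with $a\in W_1$ and $b\in W_2$. Choose $x\in U$ farthest from a fixed vertex of $U$. All neighbours of $x$ but one, say $y$, are leaves. Map $x$ to $b$, these leaves into copies of $A_b$, the vertex $y$ to $a$, the set $U\setminus\{x\}$ to $J_{r-1}$, and the remaining vertices to copies of $w_{r-1}$. This gives a blue $H$, a contradiction. \qed

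\section{Proof of Proposition \ref{force}}\label{sec:force}

\subsection{The construction}

The links of each picture will be covered by a family of subgraphs formed by links, called \emph{bags}. The \emph{trace} of a bag on a set $A$ of cells is the multigraph whose vertices are the cells in $A$ that it meets and whose edges are its links between these cells. A family of bags is a \emph{forest on $A$} if it can be ordered so that each trace meets the union of the earlier ones in nothing, in one cell, or in one link with its two cells. As with any tree-decomposition, the order can start with any bag. A forest on $A$ is also a forest on each subset of $A$. A picture is \emph{locally a forest} if, for every set $A$ of at most $\ell$ cells, the links within $A$ are covered by a forest on $A$. A frame, with its tiles as bags, is locally a forest.

A \emph{test} in a picture $X$ consists of a link $f$, a nonempty forest $T\subseteq H$ without isolated vertices, and a map $\sigma$ from $V(H)$ to the ends of $f$ that sends each edge of $T$ onto $f$. Join the components of $T$ into a tree $\hat T$ by new paths, each with more than $\ell$ inner vertices and of such parity that $\sigma$ extends to $\hat T$. In a picture containing copies of $X$, a \emph{tester} for this test is a copy of $H\cup\hat T$ of the following form. Its vertices lie in distinct cells and have the roles of their images under $\sigma$. The edges of $\hat T$, its \emph{tree links}, are copies of $f$, placed according to $\sigma$. The edges of $H-T$, its \emph{new links}, lie in no copy of $X$ and have the colour opposite to that of $f$. A cycle of length at most $\ell$ in a tester lies in $H$, so the trace of a tester on at most $\ell$ cells is sparse.

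\begin{lemma}\label{tests}
Let $X$ be locally a forest, with a finite nonempty set of tests. There is a picture $X'$ consisting of testers and of pairwise link-disjoint copies of $X$, in which no new link is parallel to another link, such that the following hold.
\begin{enumerate}[(1)]
\item $X'$ is locally a forest, its bags being the testers and the copies of the bags of $X$.
\item If a test is assigned to each copy of $X$, then there is a tester all of whose tree links lie in copies that were assigned its test.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ have $r$ cells and $q$ tests, and let $d$ be large. Take a finite cover of $K_{r,d}$ of sufficiently large girth. View its $N$ vertices of degree $r$ as copies of $X$ and its other vertices as copies of cells, each shared by $d$ copies of $X$. The copies of a link $f$ form a $d$-regular bipartite graph with $N$ edges.

Consider a test with link $f$ and $\|\hat T\|=t$. There are at most $Nd^{t-1}$ embeddings of $\hat T$ in this bipartite graph that respect $\sigma$. Any set of at least $N/q$ of its edges contains at least $\delta Nd^{t-1}$ of them, where $\delta>0$ does not depend on $d$. To see this, repeatedly delete vertices of degree less than $d/(4q)$, which leaves at least $N/(2q)$ edges, and embed greedily.

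For each test choose $\lceil16/\delta\rceil N$ embeddings independently and uniformly at random. By Chernoff's bound and a union bound over at most $q2^N$ sets, with probability tending to $1$ each set as above contains at least $8N$ chosen trees. Call a chosen tree \emph{incident} to the copies of $X$ containing its links. A cycle in the incidence graph through $j\leq\ell^2$ trees, with $t_1,\dots,t_j$ edges, involves a connected set of at most $\sum t_i-j$ copies of $X$. There are $O(Nd^{\sum t_i-j-1})$ such configurations, each chosen $O(d^{-\sum(t_i-1)})$ times in expectation. So the expected number of these cycles is $O(N/d)$. Fix an outcome in which they can all be destroyed by deleting fewer than $N$ trees, and delete these trees. Extend each remaining tree to a tester, putting the additional vertices in new cells. Then (2) holds, since some test is assigned to at least $N/q$ copies.

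Take at most $\ell^2$ testers and copies of $X$, and add the copies incident to these testers. The copies, viewed as sets of cells, form a hypergraph without cycles, and their incidence graph with the testers is a forest. List each component of the incidence graph along that tree. Each member meets the earlier ones of its component only in one link and its cells, because a further common cell would close a cycle in the hypergraph. The components give edge-disjoint connected parts of the hypergraph, so they can be listed one after another, each meeting the earlier ones in at most one cell. Thus the family is a forest on the set of all cells. In particular, no new link is parallel to another link.

It follows that the links within a set $A$ of at most $\ell$ cells are covered by such a family. Replace each copy of $X$ in it by a forest on $A$ of its bags, starting with a bag containing the link or cell at which the copy is attached, if there is one. This proves (1).
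\end{proof}

A \emph{class} is a set of links of one colour all of whose ends have the same role. Let $T_0$ be given by Lemma \ref{forest}. Testers with $T=T_0$ in the next lemma are called \emph{light testers} of the class, and their new links are \emph{light links}.

\begin{lemma}\label{class}
Let $F$ be a nonempty class in a picture $X$ that is locally a forest. There is a picture consisting of light testers for links in $F$ and of pairwise link-disjoint copies of $X$, which is locally a forest with bags as in Lemma \ref{tests}, such that in every $H$-free colouring $F$ is monochromatic in some copy of $X$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{tests} with one test with forest $T_0$ for each link of $F$. Let $L$ be the graph formed by the light links of $X'$. Its vertices have the same role, so they lie in distinct cells. Apply Theorem \ref{girth} to $L$ with $n=\ell^2$ and take the union of the system. Put each of its vertices in a cell of its own, in this role. Extend each member of the system, with these cells, to a copy of $X'$ whose other cells are new.

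Two copies of $X'$ meet in at most one cell, or in one light link with its cells. So the links within $\ell$ cells are covered by at most $\ell^2$ copies of $X'$. These extend to a forest by Theorem \ref{girth}, and we replace its members by their bags as before.

In an $H$-free colouring, $L$ is monochromatic in some copy of $X'$. If each copy of $X$ in it had a link of $F$ in the colour of $L$, then (2) would give a monochromatic tester, which contains $H$. So in some copy of $X$ all of $F$ has the other colour.
\end{proof}

Now let $X$ be a frame. We may assume that it has a link. We construct $G$ in three steps.

First, fix an active role $p_0$. For each active role $p$, add to $X$ a disjoint blue cut tile consisting of one \emph{reference link}, with ends of roles $p$ and $p_0$. Give it two tests, namely the clean cut with each of the two bijections between sides and ends. Each other cut link gives one test. Apply Lemma \ref{tests}, and call the resulting testers \emph{cut testers}.

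Second, we define classes. The copies of each plain link of $X$ form a class. For each test and each side of its cut that spans an edge, the new links on this side, in all testers for this test, form a class. For each active role add an empty red class and an empty blue class. For every pair of a red and a blue class with the same role, add a disjoint copy of $H$ with all vertices in new cells and in this role. Colour its copy of $T_0$ red and put it in the red class, and colour its other edges blue and put them in the blue class. This copy of $H$ is a new bag, called a \emph{balancer}. Let $X''$ be the resulting picture.

Third, apply Lemma \ref{class} to the classes one after another, each time to the union of all copies of the class in the current picture. Let $G$ be the final picture. Only vertices with active roles have received additional links, so (ii) holds.

Consider an $H$-free colouring of $G$. Going back through the third step, we find a copy of $X''$ in which each class is monochromatic. Because of the balancers, for each active role either all its classes have their prescribed colours or none has. Suppose that $p$ and $p_0$ differ in this respect. Then the new links for the two tests of their reference link have different colours. Assign to each copy of $X$ the test whose new links have the colour of its reference link. By (2) we get a monochromatic tester, a contradiction. So, after a swap, all classes have their prescribed colours. If each copy of $X$ had a wrongly coloured cut link, (2) would again give a monochromatic tester. This proves (i).

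\subsection{Monochromatic subgraphs}

From now on, colours are the prescribed ones. The picture $G$ is locally a forest. Its bags are tiles, cut testers, balancers, and light testers. Its links are of three sorts.
\begin{itemize}
\item A cut link lies in exactly one tile, and otherwise only in the trees of cut testers.
\item A link of a class lies in exactly one tile, cut tester, or balancer, and otherwise only in the trees of light testers of that class.
\item A light link lies only in light testers of one class, and its colour is opposite to that of the class.
\end{itemize}

For a subgraph $Q$, let $\bar Q$ be the multigraph formed by its links, with cells as vertices. Suppose that $Q$ consists of links and that $\bar Q$ is $2$-connected, with a vertex set $A$ of at most $\ell$ cells. Here two parallel links count as a cycle and as a $2$-connected multigraph. A \emph{support} of $Q$ is an inclusion-minimal forest on $A$ covering $Q$. A \emph{joint} is a link lying in at least two of its traces.

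Since $\bar Q$ is $2$-connected and spans $A$, each bag of a support but the first is attached to the earlier ones at a joint. So the incidence graph of bags and joints is a tree, along which we may order the bags from any start. The bags containing a given cell are connected through joints at that cell. Moreover, \emph{in each trace, the joints and the links of $Q$ form a $2$-connected spanning subgraph}. For a trace with at least three cells this holds because a path leaving the trace returns at the same joint and can be replaced by it. For smaller traces it follows from minimality.

\begin{lemma}\label{support}
Let $Q$ be as above, with a support.
\begin{enumerate}[(1)]
\item If the support contains a light tester, then $Q$ contains a light link belonging to its class.
\item If all links of $Q$ belong to tiles, then the support is a single tile.
\item If $Q$ is monochromatic, then no trace contains a cut link of the opposite colour.
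\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the last light tester of this class in the order. Its trace has a cycle of joints and links of $Q$. The components of $T_0$ are induced trees, so this cycle has at least two light links. At most one of them is shared with an earlier bag, and none with a later bag.

(2) By (1) there is no light tester in the support. So the links of balancers and the new links of cut testers are neither joints nor in $Q$. Tree links contain no cycle, so only tiles remain, and these have no links in common.

(3) Suppose that a trace contains a copy $g$ of such a link $f$, which lies in a tile $Y$ of $X$. The bags reachable from $g$ through joints that are cut links are copies of $Y$ and cut testers for links of $Y$. Each of their cells corresponds to a cell of $Y$, consistently across these joints. Partition the cells of $Y$ into two sets so that $f$ crosses the partition and only cut links do. For a broken tile, let the seat be one of the sets. Pull this partition back to the bags just considered. Their other joints do not cross it, so it extends to $A$ without further crossing links. Then no link of $Q$ crosses it, although $\bar Q$ is connected and spans $A$.
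\end{proof}

Now let $Q$ be monochromatic. By (1) and (3), every joint is a cut link or a light link in the colour of $Q$, or a link of a class of the opposite colour. A plain tile in the colour of $Q$ therefore has no joints, and neither does a cut tester whose new links have this colour. If the support contains such a bag, then $Q$ satisfies (c) or (d). Assume that it contains no such bag.

Suppose that the support contains no tile in the colour of $Q$. By (3), the trace of a broken tile does not contain its seat. So in each cell all traces use one and the same vertex. The traces are sparse, and in each of them the links in the colour of $Q$ form a light graph. By Lemma \ref{glue}, $Q$ is light.

Otherwise the support contains a copy of a cut tile or broken tile $Y$ of $X$ in the colour of $Q$. Its joints lead to cut testers for links of $Y$. Their joints lead to copies of $Y$, to further such cut testers, and to light testers of the classes of their tests. A balancer has joints in only one class, since its two classes have different colours. Hence all tiles in the support are copies of $Y$, and each light tester or balancer belongs to one end of one cut link of $Y$. So each cell corresponds to a cell of $Y$, consistently across joints. Using roles, we obtain a map
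$$\pi\colon V(Q)\to V(Y)$$
that preserves roles, sends each link of a tile to its original, and sends both ends of every other link of $Q$ to the same vertex. A cell contains two vertices of $Q$ only if it is the seat of a tile in the support, and then they are the vertices $a$ and $b$ of that tile.

Suppose that $Y$ is a cut tile. Pull back by $\pi$ a shortest sequence of forest cuts making $Y$ light. The resulting cuts consist of links of tiles, so they are forests by (2). What remains of $Q$ is light by Lemma \ref{glue}. So $Q$ satisfies (e).

Let $S$ be as in (iii), not contained in a cell. A \emph{part} of $S$ is the subgraph formed by the links in a block of $\bar S$. As $\bar S$ has no bridge, the above applies to each part. If a part meets a cell at which $S$ has an edge outside the part, then the part has two vertices in that cell, since otherwise $S$ has a cut vertex. So either $S$ is a single part satisfying one of (b)--(e), or the following holds.

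\begin{quote}
$(*)$ The support of each part contains broken tiles in the colour of $S$. Distinct parts meet only in cells that are seats for both, each having two vertices there. No edge of $S$ lies inside a cell.
\end{quote}

The last statement holds because seats have the opposite colour. All these seats have the same model, so all these tiles come from the same $D$ and $e=ab$. The maps $\pi$ give the statement on roles in (f). It remains to show that $S$ contains no copy of $D$.

\subsection{Broken tiles}

Assume $(*)$. For a $2$-connected subgraph of $S$, we choose the supports of its parts inside those of the parts of $S$. Again, each of its parts has two vertices in every cell that it shares with another part.

\begin{lemma}\label{nonew}
Every copy of $P$ in $S$ lies in one tile.
\end{lemma}

\begin{proof}
Let $Q$ be a part of such a copy. Call a cell \emph{split} if it contains two vertices of $Q$. For a tile $Y$ in the support, let $Q_Y$ consist of the vertices and edges that $Q$ has in $Y$. Since $D$ is sparse, $\rho(Q_Y)\geq2m-1$, and $\rho(Q_Y)\geq2m$ if the seat of $Y$ is split. We claim that
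\begin{equation}\label{closed}
\rho(Q)\geq\rho(Q_Y).
\end{equation}

Order the support starting with $Y$. For each vertex of $Q$, credit $m$ to the first bag meeting its cell. For each edge of $Q$, debit $1$ to its tile if it has one in the support, and otherwise to the first bag containing it. The total is $\rho(Q)$, and $Y$ holds $\rho(Q_Y)$. In a later bag, call the joint with the earlier bags its \emph{entry}, and call the other links and cells of its trace \emph{fresh}. Testers make the following payments for each fresh tree link.
\begin{itemize}
\item A cut tester pays $m$ if one of the two cells of the link is split, and $1$ otherwise. The payment goes to the tile of the link. If that tile is not in the support, the payment covers a possible debit for the link.
\item A light tester pays $m$ if both cells of the link are split, and $1$ otherwise. The payment goes to the cut tester containing the link, if the support has one.
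\end{itemize}
We check that no later bag ends with a negative balance. Let it have $n$ fresh cells, $s$ of them split, and $t$ fresh tree links. Its credit is $m(n+s)$.

The entry of a tile $Y'$ is a cut link. Its cells contain three vertices of $Q$ if the seat is split and two otherwise. By the bounds on $\rho(Q_{Y'})$, the tile holds at least $-m$ or $-1$, respectively, and it is paid the missing amount.

The trace of a balancer or a light tester is sparse, so it has at most $mn$ fresh links. This settles balancers. In a light tester, the fresh tree links and the entry form a forest, since each cycle has two light links. So we can assign to the fresh tree links distinct fresh ends. Thus at most $s$ of them join two split cells, and the tester spends at most $mn+(m-1)s$.

A cut tester spends at most $mt$, as its new links are not in $Q$. If its fresh tree links and its entry form a forest, then $t\leq n$. Otherwise the entry is a new link, which closes a cycle with $d\geq2$ tree links, and $t\leq n+1$. If $s\geq1$, the credit again suffices. If $s=0$ and $j$ cells of the entry are split, then at least $d-j$ links of the cycle cost only $1$. So the tester holds at least $(m-1)(d-j)-m$. This is at least $-1$ for $j\leq1$ and at least $-m$ for $j=2$, and the light tester in which the entry was fresh pays the missing amount. This proves \eqref{closed}.

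Suppose that the copy of $P$ has two vertices in some cell. Then each of its parts has a split seat, and so has $\rho\geq2m$ by \eqref{closed}. The parts can be ordered so that each meets the earlier ones in at most two vertices. Hence $\rho(P)\geq2m$, which is false. So the copy is a single part $Q$ without split cells.

Suppose that every tile in its support has only two cells in its trace. Merging the parallel links in these traces, we see from Lemma \ref{glue} that some tester or balancer contains $P$ in the colour of $S$. But its links of this colour form a light graph. So $|Q_Y|\geq3$ for some tile $Y$. By \eqref{closed} and the minimality of $P$, we get $Q_Y=Q$.
\end{proof}

Suppose that $\varphi$ is an embedding of $D$ in $S$. Let $\Theta$ be the core of $D$ containing $e$.

\begin{lemma}\label{cores}
The image of each core lies in one tile, where it corresponds to a core other than $\Theta$.
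\end{lemma}

\begin{proof}
Write the image as $\psi(\Theta)$ for an embedding $\psi$. By Lemma \ref{nonew}, its edges are links of tiles and correspond to edges of $D^*$. By Lemma \ref{support}(2), each of its parts lies in one tile. If there is only one part, it corresponds to a copy of $\Theta$ in $D^*-e$. By maximality, this is a core other than $\Theta$.

Suppose that there are several parts. Each meets the others only in its vertices $a$ and $b$. So each of its edges lies on a path from $a$ to $b$ within the part, and therefore corresponds to an edge of $\Theta-e$. For $h\in E(\Theta)$, let $f(h)$ be the edge corresponding to $\psi(h)$. Let $\lambda(h)$ be the length of a shortest cycle in $\Theta$ through $h$ and $e$. Let $n_r(h)$ count the edges of $\Theta$ lying on a cycle of length at most $r$ through $h$.

If the image of such a cycle leaves the part of $\psi(h)$, it consists of a path from $a$ to $b$ through $\psi(h)$ in this part and at least two more edges. Closing the path with $e$ shows that $\lambda(f(h))<r$. Hence for $r\leq\lambda(f(h))$ the map $f$ sends the edges counted by $n_r(h)$ injectively to those counted by $n_r(f(h))$, and it misses $e$. This contradicts Lemma \ref{period}.
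\end{proof}

Let $E$ be the set of edges of cores of $D$, and call their ends \emph{core vertices}. For $h\in E$, let $Y_h$ be the tile containing $\varphi(h)$ and let $f(h)\in E$ be the corresponding edge of $D$. Since $e$ is good, $f(h)$ avoids $a$ and $b$. By Lemma \ref{support}(2), applied to the image of the core, $Y_h$ belongs to the support of the part of $S$ containing $\varphi(h)$. The image of a core vertex is therefore not in a seat. It lies in just one part of $S$, and $\pi$ sends it to a core vertex other than $a$ and $b$. Let $\lambda(h)$ be the length of a shortest cycle in $D$ that contains $h$ and at least one of $a$ and $b$.

\begin{lemma}\label{shorter}
If a cycle $C$ in $S$ contains $\varphi(h)$ and is not contained in $Y_h$, then $\|C\|>\lambda(f(h))$.
\end{lemma}

\begin{proof}
Identify $Y=Y_h$ with $D-e$, and let $Q$ be the part containing $\varphi(h)$. Follow $C$ from $\varphi(h)$ in both directions until it reaches $a$ or $b$, or until its next edge is not in $Y$. This gives a path $C_0$ in $Y$ with distinct ends.

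Suppose that $w\notin\{a,b\}$ is an end of $C_0$, and follow $C$ onwards until it returns to a cell in the trace of $Y$. It leaves and returns at the two cells of a joint. The joints of $Y$ are cut links, so $w$ is adjacent in $D$ to $a$ or $b$, and this \emph{excursion} ends at $a$ or $b$. The excursion consists of links of $Q$ and of detours through other parts, each detour joining the two vertices of $Q$ in a seat. By Lemma \ref{support}(2), one of these links of $Q$ belongs to no tile, as they close a cycle of cells with the joint. Apply $\pi$, replacing each detour by $e$. This gives a strictly shorter walk in $D$. So the excursion is longer than the distance in $D$ between its ends.

If $C_0$ has ends $a$ and $b$, close it with $e$. The rest of $C$ has at least two edges.

Suppose that its ends are $w$ and one of $a,b$, say $a$. If $w$ is adjacent to $a$, close $C_0$ with $wa$. This gives a cycle because $f(h)$ avoids $a$, and the rest of $C$ has at least two edges. Otherwise close $C_0$ with the path $wba$. Now the rest of $C$ has at least three edges, whether the excursion from $w$ ends at $a$ or at $b$.

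If neither end is $a$ or $b$, close $C_0$ through $a$, $b$, or both, with at most three edges. The rest of $C$ contains two excursions and so has at least four edges.

In each case we get a cycle in $D$ that is shorter than $C$ and contains $f(h)$ and one of $a,b$.
\end{proof}

Let $n_r(h)$ count the core vertices lying on a cycle of length at most $r$ through $h$ in $D$. If $r\leq\lambda(f(h))$, then $\varphi$ maps all these cycles into $Y_h$ by Lemma \ref{shorter}. So $\pi\circ\varphi$ sends the vertices counted by $n_r(h)$ injectively to those counted by $n_r(f(h))$, and it misses $a$ and $b$. For $r=\lambda(f(h))$, one of $a,b$ is counted by $n_r(f(h))$. This contradicts Lemma \ref{period}. Thus $S$ contains no copy of $D$ and satisfies (f), which completes the proof of Proposition \ref{force}. \qed

\section{Concluding remarks}\label{sec:conclusions}

We have shown that two connected graphs are Ramsey equivalent only if they are isomorphic. The argument for Lemma \ref{cores} shows that a $2$-connected graph $\Theta$ never appears when the edges of a multigraph are replaced by copies of $\Theta-e$, attached at the ends of $e$. A related statement, that forests of copies of a sufficiently connected graph contain no additional copies, was proved by Reiher, R\"odl, and Schacht \cite{RRS}.

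Our proof uses that excluding one colour from an edge determines its colour, so it covers two colours only. Equivalence may depend on the number of colours for disconnected graphs \cite{CLR}. We leave open whether Theorem \ref{main} holds for every number of colours.

\end{document}
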